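# Wasserstein Barycenters in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal transport can be solved to high accuracy in almost-linear time. The fixed-support Wasserstein barycenter of $m$ measures on $N$ points is not a flow problem, and the best known bound that is linear in its size is $\widetilde O(mN^2/\varepsilon)$. In this paper we remove the factor $1/\varepsilon$. For all $m$ and $N$ and every inverse-polynomial accuracy, we compute a barycenter and its transport plans in $(mN^2)^{1+o(1)}$ arithmetic operations. The method alternates between the transport potentials and the coefficients with which earlier steps are combined. For $m\le N$ we accelerate it with a momentum term.

## 1. Introduction

Let $S_N$ be the probability simplex, and let $\mathcal U(p,q)$ be the set of nonnegative matrices with marginals $p,q$. Given $p_1,\dots,p_m\in S_N$, weights $w\in S_m$ and costs $C_l\in\mathbb R_+^{N\times N}$, the Wasserstein barycenter (WB) problem is
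$$\min_{q\in S_N}\sum_{l=1}^m w_lW_l(q),\qquad W_l(q)=\min_{X\in\mathcal U(p_l,q)}\langle C_l,X\rangle .\tag{1}$$
The standard method, Iterative Bregman Projections (IBP), is alternating minimization for a regularized dual. Guminov, Dvurechensky, Tupitsa and Gasnikov [1] combined it with momentum and reduced its dependence on the accuracy from $\varepsilon^{-2}$ to $\varepsilon^{-1}$. We ask whether any power of $1/\varepsilon$ is needed.

**Related work.** Table 1 lists the known bounds for costs in $[0,1]$, up to logarithms. A single transport problem takes time $N^{2+o(1)}$ by minimum-cost flow [2], but Lin et al. [3] showed that the linear program (1) is not a minimum-cost flow problem when $m,N\ge3$. The splitting method of [4] has complexity $O(mN^2/\varepsilon)$ for a KKT residual. The interior-point method of [5] costs $O(mN^3)$ per iteration, and that of [6] makes about $\sqrt{mN}$ passes over the program.

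*Table 1. Algorithms for Wasserstein barycenters.*

| Algorithm | Complexity |
|---|---|
| IBP [7] | $mN^2/\varepsilon^2$ |
| Accelerated IBP [1] | $mN^{5/2}/\varepsilon$ |
| FastIBP [3] | $mN^{7/3}/\varepsilon^{4/3}$ |
| Area convexity [8] | $mN^2/\varepsilon$ |
| Cutting planes [9] with the oracle [2] | $mN^{3+o(1)}$ |
| This paper | $(mN^2)^{1+o(1)}$ |

**Our contributions.** We prove the following.

**Theorem 1.** *Let $\varepsilon\ge(mN)^{-O(1)}\max_l\|C_l\|_\infty$. A randomized algorithm finds, with high probability, $q\in S_N$ and plans $X_l\in\mathcal U(p_l,q)$ whose weighted cost is within $\varepsilon$ of the optimum of (1). It uses $(mN^2)^{1+o(1)}$ arithmetic operations in expectation.*

This matches the size of the program up to a subpolynomial factor. As in [1], we count operations on real numbers, here field operations, square roots and comparisons. We make no claim about bit complexity: for $m\le N$ we use a block Krylov solver that relies on exact arithmetic.

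Several ideas are borrowed. The determinant potential and the column masses in Section 2 are modelled on Vaidya's method [10] and on Lewis weights [6]. Descent along minimum-ratio cuts comes from [2, 11], tracking slacks through expanders from [12], and sampling with reweighting from Clarkson [13]. The momentum step is a variant of Douglas–Rachford splitting. Charging failed steps to a low-rank model also appears in [14].

**Paper organization.** Section 2 introduces a procedure that enforces the $N$ constraints linking the measures. Section 3 uses it to treat $m\ge N$, and Section 4 adds momentum to treat $m\le N$. Section 5 derives Theorem 1. The lemmas are proved in the supplement.

## 2. Alternating Minimization with Memory

Put $n=2mN$ and $E=mN^2+2n$. Consider a graph with $E$ edges, a root, and $n$ other vertices of degree at most $N+2$. The vertices carry potentials $y\in\mathbb R^n$, and the root has potential $0$. The edge slacks are $s(y)=s^0+By$, where $B$ is the signed incidence matrix and $1\le s^0\le4$. The edges at the root are $2n$ *box edges* expressing $|y_i|\le4$. Slacks are therefore at most $12$ on $P=\{y:s(y)\ge0\}$. We study
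$$\min\{\langle c,y\rangle:\ y\in P,\ Ay=0\}.\tag{2}$$
Here $\|c\|_1\le1$. The matrix $A\in\mathbb R^{N\times n}$ has at most $n$ nonzero entries, all in $[-1,1]$, and $N$ of its columns form the identity times a number at least $1/m$.

We call $(y,v)$ an *$\varepsilon$-pair* if $y$ is feasible for (2) and
$$\langle c+A^Tv,\,y'-y\rangle\ge-\varepsilon\qquad\text{for all }y'\in P.$$

Throughout, $E$ is large and $E^{-O(1)}\le\varepsilon\le1$. "Polynomial" means $E^{O(1)}$. Fix an integer $Z=E^{o(1)}$ that grows faster than every power of $\log E$ and bounds the overheads of all the tools cited below. Put
$$\eta=Z^{-3},\qquad \xi=Z^{-19},\qquad\lambda=Z^{-39}.$$
For a scale $\mu>0$ and a price $v\in\mathbb R^N$, write $c_v=c/\mu+A^Tv$.

Algorithm 1 announces prices and receives steps that need not satisfy $Ah=0$. It restores this constraint by slightly reweighting stored *columns* $h_i$. These are some initial columns, whose images under $A$ span $\mathbb R^N$, and the steps accepted so far.

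Column $i$ has a coefficient $\theta_i$, an anchor $\bar\theta_i$, a radius $d_i$ and a mass $\omega_i$. It starts with $\theta_i=\bar\theta_i=0$ and $d_i=\xi$. Its starting mass is $2$ for an initial column and $\lambda$ otherwise. With $r_i=Ah_i$, define
$$\hat h=\sum(\text{accepted steps})+\sum_i\theta_ih_i,\qquad S=\frac{21\gamma}{\lambda}\sum_i\omega_i\frac{(\theta_i-\bar\theta_i)^2}{d_i^2},$$
$$H=\sum_i\frac{d_i^2}{\omega_i}r_ir_i^T,\qquad \kappa_i=\frac{d_i^2}{\omega_i}r_i^TH^{-1}r_i .$$
Let $H_0$ be the initial value of $H$.

**Algorithm 1 (Coordinator).** Input: $\mu,\gamma>0$, an integer $T$, and initial columns.

1. While some $\kappa_i>2\omega_i$, *double*: set $\bar\theta_i=\theta_i$ and replace $\omega_i$ by $2\omega_i$.
2. If some $|\theta_i-\bar\theta_i|\ge d_i$, *shrink*: set $\bar\theta_i=\theta_i$, divide $d_i$ by $\sqrt2$ if $d_i>\xi/T$, and go to 1.
3. Move $\theta$ in a straight line toward the minimizer of $\langle c/\mu,\hat h\rangle+S$ subject to $A\hat h=0$. If some $|\theta_i-\bar\theta_i|$ reaches $d_i$, stop there and go to 2. Otherwise announce the multiplier $v$, which satisfies $\langle c_v,h_i\rangle+\partial S/\partial\theta_i=0$ for all $i$.
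4. Perform a *round*. Receive a step $h$. Take the largest $\alpha\le1$ such that $r=\alpha Ah$ satisfies $r^TH^{-1}r\le\lambda^2/(2\xi^2)$. Subtract $(d_i^2/\omega_i)r_i^TH^{-1}r$ from each $\theta_i$. Accept $\alpha h$, store it as a column, and go to 1.

Doublings, shrinks and rounds are called *operations*.

**Lemma 2.** *After $t\le T$ operations, $A\hat h=0$ and $\|\theta\|_\infty\le Z^{-18}$. If $t_1$ rounds had $\alpha=1$, then*
$$\langle c/\mu,\hat h\rangle+\frac{\gamma t}4\le\sum_{\rm rounds}\alpha\langle c_v,h\rangle+\gamma t_1+\frac\gamma\lambda\ln\frac{\det H}{\det H_0}.\tag{3}$$
*Moreover, $H\preceq H_0+(\xi^2/\lambda)\sum_{\rm rounds}rr^T$. The prices are polynomially bounded if the input, $1/\mu$ and $H_0^{-1}$ are.*

*With $\nu$ initial columns, an operation costs $O(1)$ solves with $H_0$, $O(1)$ products with the matrix of initial $r_i$ or its transpose, and $O(n+\nu+NT)$ further work.*

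## 3. The Case of Many Measures

**Theorem 3.** *With high probability, an $\varepsilon$-pair can be found in $(E+N^3)E^{o(1)}$ operations.*

We use two published tools.

**(F1) Minimum-ratio cuts** [11, Definition 5.2 and the theorems following it]. A deterministic data structure maintains capacities $\bar\ell\in[E^{-O(1)},E^{O(1)}]$, a polynomially bounded vertex gradient $g$, and potentials. Updating an edge or a gradient entry, or reading a potential, takes amortized time $Z$. The structure holds an implicit cut vector $\mathbf 1_U$. It reports $\langle g,\mathbf 1_U\rangle$ and a number $L\ge\|\bar\ell\circ B\mathbf 1_U\|_1$ such that
$$\frac{\langle g,\mathbf 1_U\rangle}{L}\le\frac1Z\min_{h\ne0}\frac{\langle g,h\rangle}{\|\bar\ell\circ Bh\|_1}.$$
A *toggle* adds $(\eta/L)\mathbf 1_U$ to the potentials. It returns a list containing every edge on which $\bar\ell_e(By)_e$ has changed by $\eta$ since the edge was last updated or returned. The amortized time and list size are at most $Z/\eta$. (We let the root balance the gradient and read potentials relative to it.)

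**(F2) Dynamic expanders** [15, Theorem 4.3]. Under adaptive edge insertions and deletions, one can maintain with high probability a partition of the edges into pieces of conductance $\varphi\ge1/\mathrm{polylog}\,E$, with $\widetilde O(n)$ vertices in total, in polylogarithmic amortized time.

In a graph of conductance $\varphi$, let $h_*$ be a degree-weighted median of a vector $h$. Integrating over level sets gives
$$\sum_i\deg(i)\,|h_i-h_*|\le\varphi^{-1}\sum_{\text{edges }ij}|h_i-h_j|.\tag{4}$$

The algorithm works in phases, each of which decreases
$$F(y)=\langle c/\mu,y\rangle+\sum_e\ln\frac{12}{s_e(y)}.$$
Reweighting old steps is safe only if no slack has oscillated much. We therefore use a barrier that stiffens when a slack moves. Edge $e$ has a weight $\beta_e$, a record $\rho_e$ and a checkpoint value $\sigma_e$. Define its *pressure* $a_e$, and the functions $\ell_e$ and $\Phi$, by
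$$a_e(s)=\beta_e\max\{1,\rho_e/s\}^Z,\qquad\ell_e(s)=\frac{a_e(s)}s,\qquad\Phi(y)=\sum_e\int_{s_e(y)}^{12}\ell_e(s)\,ds .$$
The function $\Phi$ is convex. In (F1) we keep $\bar\ell_e=\ell_e(\bar s_e)$ and $g=c_v-B^T\bar\ell$. To *refresh* $e$ is to reset $\bar s_e$ to its current slack.

**Algorithm 2 (One phase).** Input: $\mu$, and a feasible $y^0$ with $s(y^0)\ge E^{-O(1)}$.

Set $y=y^0$, $\beta_e=1$ and $\rho_e=\sigma_e=\bar s_e=s_e(y^0)$. Put $T=NZ^{41}$, $J=\lceil E/T\rceil$ and $\gamma=JZ^{-5}$. The initial columns are the $N$ coordinate vectors of the identity block of $A$, multiplied by $\min_es_e(y^0)$. Run Algorithm 1 for $T$ operations, serving each round as follows.

1. Load the price $v$ and perform $J$ toggles, refreshing the returned edges after each. If the reported ratio exceeds $-1/(2Z)$ before some toggle, *halt* the phase.
2. Offer the total displacement $h$, obtain $\alpha$, and replace $y$ by $y+\alpha h$. Undo the rejected part by an explicit offset to the stored potentials.
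3. Select a set of edges containing every $e$ for which the sum of $|(Bh)_e|$ since its last checkpoint exceeds $\eta\sigma_e$. *Checkpoint* each of them: set $\sigma_e=s_e(y)$ and $\rho_e=\max\{\rho_e,\sigma_e\}$, multiply $\beta_e$ by $1+Z^{-10}$, and refresh $e$.

Output $\hat y=y^0+\hat h$.

**Lemma 4.** *Step 3 can be implemented so that, with high probability, a phase costs $(E+N^3)Z^{O(1)}$ and the following hold.*

*a) At all times, including during toggles, the current slacks satisfy $\sum_ea_e(s_e)\le2E$, $\ s_e\ge\rho_e/2$ and $|\ell_e(s_e)-\bar\ell_e|\le5Z\eta\bar\ell_e$.*

*b) The checkpoints increase $\Phi$ by at most $Z^{-6}E$ in total.*

*c) $|s(\hat y)-s(y)|\le Z^{-6}s(y)$ entrywise.*

*Proof of Theorem 3.* Suppose a phase does not halt. By a), a toggle changes $\langle c_v,\cdot\rangle+\Phi$ by at most $-\eta/(2Z)+5Z\eta^2\le-Z^{-5}$. By convexity,
$$\alpha\langle c_v,h\rangle+\Phi(y+\alpha h)-\Phi(y)\le-\alpha\gamma .$$
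Sum this over the rounds and use (3), where $\ln(\det H/\det H_0)=O(N\log E)$. The function $\Phi$ dominates the barrier in $F$ and initially equals it at $y^0$. Since $\gamma T\ge Z^{-5}E$, parts b) and c) give
$$F(\hat y)-F(y^0)\le-\gamma T/4+\gamma NZ^{40}+3Z^{-6}E\le-Z^{-6}E .$$

Suppose instead that the phase halts. Then $\langle g,h\rangle\ge-\frac12\|\bar\ell\circ Bh\|_1$ for every $h$. Take $h=y'-\hat y$ with $y'\in P$, so that $Bh\ge-s(\hat y)$. By c) and step 3, $s_e(\hat y)\le1.01\rho_e$. With a), this gives
$$\langle c_v,y'-\hat y\rangle\ge-\tfrac32\sum_e\bar\ell_es_e(\hat y)\ge-7E .$$
Thus $(\hat y,\mu v)$ is a $7\mu E$-pair.

Start with $y^0=0$ and $\mu=1$. After a halt, finish if $7\mu E\le\varepsilon$, and otherwise halve $\mu$. Start each new phase at $(1-\varepsilon/(100E))\hat y$. This keeps the slacks inverse-polynomial and increases $F$ by at most $1$. When a value of $\mu$ is first used, $F$ is within $O(E\log E)$ of its infimum over the feasible set. Each of the $O(\log E)$ values of $\mu$ therefore needs at most $Z^7$ phases. ∎

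## 4. Primal-Dual Extension with Momentum

The term $N^3$ in Theorem 3 comes from about $N$ rounds of dense linear algebra. For $m\le N$ we reduce the number of rounds to about $\sqrt n$, and the cost of each to about $N\sqrt n$.

**Theorem 5.** *If $m\le N$, an $\varepsilon$-pair can be found with high probability in $E^{1+o(1)}$ expected operations.*

We use four more tools.

**(F3) Minimum-cost flow** [2, 11]. For polynomially bounded integer data, an optimal flow and optimal dual potentials can be found in almost-linear time.

**(F4) Expander decomposition** [16, Theorem 1.2]. In nearly linear time, with high probability, the vertices of a multigraph can be partitioned into parts inducing conductance $\varphi\ge1/\mathrm{polylog}\,E$, with at most a quarter of the edges between parts.

**(F5) Oblivious routing** [17]. For a connected graph with polynomially bounded length ratios, one can build in nearly linear time a linear map that routes every demand at $\ell_1$-cost within a polylogarithmic factor of optimal. The map and its transpose can be applied in nearly linear time.

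**(F6) Block Krylov solver** [18]. Suppose a positive definite $N\times N$ matrix can be applied in $M\ge N$ operations, and let $1\le b\le N$. After a randomized preprocessing of cost $\widetilde O(NM+Nb^2)$, each linear system in this matrix can be solved exactly in $\widetilde O(NM/b+Nb)$ operations. (The inverse is represented by two block Krylov matrices and the inverse of a block Hankel matrix with $b\times b$ blocks.)

A *chart* is a family of vertex clusters $U$, each with a scale $\sigma_U\in[E^{-O(1)},12]$, such that $\sum_U|U|\le nZ$. It *covers* $y$ if every edge $e$ has both ends in a cluster with $\sigma_U\le s_e(y)$.

Give each cluster an extra coordinate $h_U$, which $B$, $A$ and $c$ ignore. Define
$$(Dh)_{U,i}=\frac{h_i-h_U}{\sigma_U}\quad(i\in U),\qquad\mathcal N(h)=\min_{(h_U)}\|Dh\|_1 .$$
If the chart covers $y$, then
$$\frac{(Bh)_e}{s_e(y)}\ \text{ is a difference of two entries of }Dh\text{, times a fixed factor in }(0,1].\tag{5}$$

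Put $\Lambda=nZ^3$. A feasible $y$, a price $v^0$ and a chart covering $y$ are *$\mu$-central* if
$$\mathcal N(y'-y)\le\mu^{-1}\langle c+A^Tv^0,y'-y\rangle+\Lambda\qquad\text{for all }y'\in P.\tag{6}$$
In this case $(y,v^0)$ is a $\Lambda\mu$-pair.

The matrix $D$ is the length-scaled incidence matrix of a connected union of stars. Transposing (F5) for this graph gives a map $Q$, with products in time $nZ^{O(1)}$, such that
$$QD=I,\qquad\|DQ\|_{\infty\to\infty}\le Z .$$
Put $G=AQ$, so that $GD=A$. Write $x_e(h)=1+s_e(y+h)/s_e(y)$. Let $\pi$ be the concave piecewise linear interpolant of $\log_2$ at $1,2,4,\dots$, extended linearly below $1$.

**Algorithm 3 (Centering with momentum).** Input: a $\mu$-central triple and a multiset $R$ of at most $nZ$ edges.

Put $K=Z^{40}\sqrt n$, $\gamma=n/K$ and $T=\lceil KZ^4\rceil$. Start with velocity $u=0$, diagonal matrix $W=I$, and sampling weight $1$ on every edge. Run Algorithm 1 with the columns of $Q$ as initial columns. Serve each round as follows, until the numbers $\tau$ below sum to $1$.

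1. Sample $nZ^{10}$ edges independently, in proportion to their weights. An edge is *explicit* if it is in this sample, is in $R$, is a box edge, or meets the vertex of a released coordinate.
2. Subject to $s_e(y+h)\ge0$ on the explicit edges, minimize
$$\langle c_v,h\rangle+\tfrac12\|Dh-u\|_W^2+\tfrac18\|Dh\|_1-Z\sum_{e\in R}\pi(x_e(h)).\tag{7}$$
Put $z=Dh$ and $\Delta=z-u$.
3. Offer $\delta h$, obtain $\alpha$, and put $\tau=\alpha\delta$, where
$$\delta=\min\Big\{\frac1K,\ \frac{\eta}{\|\Delta\|_W},\ \frac{8\gamma}{\|z\|_1},\ 1-\sum_{\rm earlier}\tau\Big\}.$$
4. Compute $v'=(GW^{-1}G^T)^{-1}G\Delta$ and add $K\tau(\Delta-W^{-1}G^Tv')$ to $u$. *Release* each coordinate $j$ with $W_{jj}=1$ and $|u_j|\ge\eta K$, by setting $W_{jj}=T^{-2}$.
5. Draw $\vartheta$ uniformly from $[0,4\eta]$. If $\vartheta\ge\eta/T$, double the weight of each edge whose violation $\chi_e=\tau(1-x_e(h))_+$ exceeds $\vartheta$.

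Output $y_R=y+\frac34\hat h$ and $v_R=\frac14v^0+\frac34\mu\bar v$, where $\bar v=\sum\tau(v+v')$.

Releasing removes almost all the inertia of a fast coordinate. The kinetic energy lost in doing so pays for the rounds that Algorithm 1 then needs to control it.

**Lemma 6.** *Let $m\le N$. Algorithm 3 takes $EZ^{O(1)}$ expected operations. With high probability, $Ay_R=0$, $\ s(y_R)\ge s(y)/8$, and for all $y'\in P$,*
$$\frac Z{40}\sum_{e\in R}\frac{s_e(y')}{s_e(y_R)}\le\mu^{-1}\langle c+A^Tv_R,y'-y_R\rangle+\frac\Lambda3 .\tag{8}$$

*Proof of Theorem 5.* The point $0$, the price $0$ and a single cluster of scale $1$ are $1$-central. We show how to pass from $\mu$ to $\mu/2$ while losing a factor of at most $8$ in the slacks. Then $O(\log E)$ repetitions suffice, and the slacks stay inverse-polynomial.

Let $J=\lceil\log_2E\rceil+1$. For each power of two $\sigma\in[\min_es_e(y)/16,\,12]$, let $\mathcal E_\sigma$ initially contain all edges. For $j=1,\dots,J$ do the following, always with the same central triple.

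- Draw $\Theta(n\log E)$ uniform samples from each nonempty $\mathcal E_\sigma$, and let $R_j$ be the multiset of all samples. Run Algorithm 3 to obtain $(y_j,v_j)$.
- For each $\sigma$, apply (F4) to its samples with $s_e(y_j)\le2J\sigma$. Add the parts to the new chart, with scale $\sigma$.
- Keep in $\mathcal E_\sigma$ only the edges that join different parts and have $s_e(y_j)\le2J\sigma$.

The retained set is determined by a vertex partition and a sign pattern of $E$ affine functions on $\mathbb R^n$. It therefore has $E^{O(n)}$ possible values. It contains at most a quarter of the samples. By Hoeffding's inequality and a union bound, $|\mathcal E_\sigma|$ at least halves with high probability, so it ends empty.

Let $y^+$ and $v^+$ be the averages of the $y_j$ and the $v_j$. An edge with $s_e(y^+)\in[\sigma,2\sigma)$ has $s_e(y_j)\le2J\sigma$ for every $j$. It must therefore have left $\mathcal E_\sigma$ by falling inside a cluster. So the new chart covers $y^+$.

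Write $\mathcal L(y')=\mu^{-1}\langle c+A^Tv^+,y'-y^+\rangle$. Averaging (8) and using $Ay_j=0$ gives
$$\Sigma(y'):=\frac Z{40J}\sum_j\sum_{e\in R_j}\frac{s_e(y')}{s_e(y_j)}\le\mathcal L(y')+\frac\Lambda3 .$$
By (4) and $Z\ge80J^2/\varphi$, the new chart satisfies
$$\mathcal N(y'-y^+)\le\frac{2J}\varphi\sum_j\sum_{e\in R_j}\frac{s_e(y')+s_e(y^+)}{s_e(y_j)}\le2\Sigma(y')+\Sigma(y^+)\le2\mathcal L(y')+\Lambda .$$
This is (6) for $\mu/2$. ∎

## 5. Application to Wasserstein Barycenter

*Proof of Theorem 1.* Scale the costs to $[0,1]$ and add $1$ to every entry, which shifts the objective by a constant. Let $y=(f_l,g_l)_{l\le m}$, and define $P$ by $f_{li}-g_{lj}\le C_l^{ij}$ and $\|y\|_\infty\le4$. Put
$$\langle c,y\rangle=-\sum_lw_l\langle p_l,f_l\rangle,\qquad Ay=\sum_lw_lg_l .$$
This is an instance of (2). Compute an $\varepsilon/2$-pair $(y,v)$ by Theorem 3 if $m\ge N$, and by Theorem 5 otherwise.

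Let $q$ be a point of $S_N$ nearest to $v$ in $\ell_1$. It is obtained by normalizing $v_+$, and is arbitrary if $v_+=0$. By the minimax theorem, some $\zeta\in[-1,1]^N$ satisfies $\langle\zeta,v\rangle-\max_j\zeta_j=\|v-q\|_1$.

Since the costs lie in $[1,2]$, there are optimal potentials for $W_l(q)$ with $\|g_l^*\|_\infty\le1/2$ and $\|f_l^*\|_\infty\le5/2$. The point $y'$ given by $f_l'=f_l^*-(\max_j\zeta_j)\mathbf 1$ and $g'_l=g_l^*-\zeta$ lies in $P$, and
$$\langle p_l,f'_l\rangle-\langle v,g'_l\rangle=W_l(q)-\langle v-q,g_l^*\rangle+\|v-q\|_1\ge W_l(q).$$
Hence
$$\sum_lw_lW_l(q)\le-\langle c+A^Tv,y'\rangle\le-\langle c,y\rangle+\varepsilon/2 .$$
Because $Ay=0$, weak duality shows that $-\langle c,y\rangle$ is at most the optimum of (1).

To obtain plans, round the $m$ transport problems to a fine inverse-polynomial grid and solve them by (F3). Restore the exact marginals by [19, Algorithm 2 and Lemma 7]. That procedure takes $O(N^2)$ operations per plan and moves it in $\ell_1$ by at most twice its marginal error. ∎

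## 6. Conclusions

Fixed-support barycenters, like optimal transport, can be computed to high accuracy with an almost-linear number of arithmetic operations. Our subpolynomial factors are large, so the result is theoretical. It remains open whether the same bound holds for bit complexity.

# Supplementary materials

## 7. Omitted proofs in Section 2: Alternating Minimization with Memory

*Proof of Lemma 2.*

**Invariants.** The correction in step 4 changes $\sum_i\theta_ir_i$ by $-r$, so $A\hat h=0$ is preserved. By Cauchy–Schwarz, it moves $\theta_i$ by at most
$$d_i\sqrt{\kappa_i/\omega_i}\,\sqrt{r^TH^{-1}r}\le d_i\lambda/\xi\le d_i.$$
Hence $|\theta_i-\bar\theta_i|\le2d_i$ always.

Shrinks that reduce the radius move an anchor by at most $7\xi$ in total, and the other shrinks move it by at most $2\xi$. Since $\kappa_i\le1$, a column is doubled at most $\log_2(1/\lambda)$ times, and each doubling moves its anchor by at most $2\xi$. Thus $|\theta_i|\le Z\xi$.

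The bound on $H$ holds because no term of $H$ ever increases. The bound on $v$ follows from the equations in step 3 for the initial columns, since $d_i\ge\xi/(2T)$.

**Potential.** Define
$$V=\ln\det H-18\sum_i(\kappa_i-\omega_i/2)_+,\qquad\Psi=\langle c/\mu,\hat h\rangle+S-\frac\gamma\lambda V .$$
Call the sum in $V$ the *excess*. It is initially zero. Step 3 does not increase $\Psi$.

Halving the $i$-th term of $H$ changes $\ln\det H$ by $\ln(1-\kappa_i/2)\ge-\kappa_i$. It replaces $\kappa_i$ by some $\kappa_i'\in[\kappa_i/2,\kappa_i]$. No other $\kappa_j$ decreases, and together they gain $\kappa_i-\kappa_i'$, because $\sum_j\kappa_j=N$.

**Shrinks.** Before a shrink, $\kappa_j\le2\omega_j$ for all $j$. So $V$ falls by at most $2\omega_i+18\omega_i$, while $S$ falls by at least $21\gamma\omega_i/\lambda$. Since $\omega_i\ge\lambda$, $\Psi$ falls by at least $\gamma$.

**Doublings.** A round does not increase any old $\kappa_j$, and its new column has $\kappa\le\lambda/2$. Doublings therefore occur only in a sequence following a shrink. Use a superscript $\circ$ for values just before that shrink.

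As long as no column has been doubled twice in the sequence, $H\succeq H^\circ/4$. A doubled column then has $\kappa_i\le2\kappa_i^\circ\le4\omega_i^\circ=2\omega_i$, so it is not doubled again. Every other column has $\kappa_i\le8\omega_i$.

When column $i$ of mass $\omega_i$ is doubled, $\kappa_i'>\omega_i$. Its excess goes from $\kappa_i-\omega_i/2$ to $\kappa_i'-\omega_i$, so the total excess falls by at least $\omega_i/2$. Hence $V$ rises by at least $9\omega_i-8\omega_i$. Since $S$ does not increase, $\Psi$ falls by at least $\gamma$.

**Rounds.** By the equations in step 3, $\langle c/\mu,\hat h\rangle+S$ changes by exactly
$$\alpha\langle c_v,h\rangle+\frac{21\gamma}\lambda r^TH^{-1}r ,$$
and the last term is at most $\gamma/12$. The excess does not increase. The quantity $\ln\det H$ rises by $\ln(1+\xi^2r^TH^{-1}r/\lambda)$, which equals $\ln(1+\lambda/2)\ge\lambda/3$ if $\alpha<1$. Thus $\Psi$ changes by at most $\alpha\langle c_v,h\rangle-\gamma/4+\gamma\mathbf 1_{\alpha=1}$.

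Summing over the operations, and using $S\ge0$ and $V\le\ln\det H$, gives (3).

**Cost.** An operation changes $H$ by rank at most one. By the Sherman–Morrison formula we store $H^{-1}$ as $H_0^{-1}$ plus at most $T$ rank-one terms. We update $\kappa_i$ for the non-initial columns in time $O(NT)$. Initial columns are never doubled, so their $\kappa_i$ are not needed. The minimizer in step 3 is
$$\theta_i=\bar\theta_i-\frac{\lambda d_i^2}{42\gamma\omega_i}\langle c_v,h_i\rangle .$$
Substituting it into $A\hat h=0$ gives one linear system for $v$ with matrix $H$. ∎

## 8. Omitted proofs in Section 3: The Case of Many Measures

*Proof of Lemma 4.*

**Selecting checkpoints.** Group the edges into $O(\log^2E)$ classes according to $\lfloor\log_2\sigma_e\rfloor$ and $\lfloor\log_2a_e(\sigma_e)\rfloor$. Maintain (F2) in each class.

In a round with offered step $h$, first select and remove the edges with $|(Bh)_e|>\sigma_e$. All of them were returned by (F1) during the round. Then, in each piece, compute a degree-weighted median $h_*$ and add $|h_i-h_*|$ to a counter at each vertex $i$.

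The *estimate* of an edge is the total increase of its two counters since its last checkpoint. We carry it over when the edge changes pieces. It bounds the corresponding sum of $|(Bh)_e|$.

In a class with $\sigma_e\in[\sigma,2\sigma)$, inspect an edge when it enters a piece, and whenever one of its counters passes a multiple of $\eta\sigma/4$. Select it if its estimate is at least $\eta\sigma/2$. An unselected edge then has estimate at most $\eta\sigma_e$, as step 3 requires. An edge is inspected $O(1)$ times per stay in a piece. Selected edges are reinserted after their checkpoint.

We prove a) by induction over time, together with the bounds below.

**Accuracy of stored slacks.** We have $\bar\ell_e\ge1/\bar s_e$. Since the last refresh of $e$, its slack has moved by at most

- $\eta\bar s_e$ through completed toggles;
- $\eta\bar s_e$ through the current toggle;
- $\eta\sigma_e\le\eta\rho_e\le2\eta\bar s_e$ through offsets, since otherwise step 3 refreshes $e$ at once.

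As $|d\ln\ell_e/d\ln s|\le Z+1$, the last claim in a) follows.

**Total pressure.** Along one toggle, $\sum_e\int\ell_e(s)\,|ds|\le2\eta$, so the pressures vary by at most $2Z\eta$ in total. The pressure at an accepted point lies between its values at the two ends of the offered step. There are at most $TJ\le2E$ toggles.

An edge starts a round within $\eta\sigma_e$ of $\sigma_e$. Also, $\ell_e(s)=\Theta(a_e(\sigma_e)/\sigma_e)$ for $|s-\sigma_e|\le2\sigma_e/Z$. So in each round,
$$\sum_ea_e(\sigma_e)\min\{1,|(Bh)_e|/\sigma_e\}=O(Z\eta J).$$
A selected edge has either $|(Bh)_e|>\sigma_e$ or estimate at least $\eta\sigma_e/4$. By (4), the sum over all checkpoints of the old values $a_e(\sigma_e)$ is therefore
$$O\Big(\frac1{\varphi\eta}\cdot Z\eta JT\Big)=O(Z^2E).$$
Adding the variation within the round, we see that the pressures at the moments of the checkpoints sum to at most $Z^3E$.

Raising a record to the current slack changes neither the pressure nor $\Phi$. Hence
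$$\sum_ea_e(s_e)\le E+4Z\eta E+Z^{-10}Z^3E\le2E .$$
In particular $(\rho_e/s_e)^Z\le2E$, so $s_e\ge\rho_e/2$. This proves a). The term of $e$ in $\Phi$ is at most $a_e(s_e)\ln(12/s_e)\le Za_e(s_e)$, which gives b).

**Total variation.** Since $\beta_e\le2E$, an edge has fewer than $Z^{11}$ checkpoints. Between consecutive checkpoints, all accepted steps but the last have total variation at most $\eta\sigma_e$ on $e$. The last has variation at most $(1+\eta)\rho_e$, where $\rho_e$ is the current record.

So the accepted steps have total variation at most $2Z^{11}\rho_e\le4Z^{11}s_e(y)$ on $e$. The initial columns contribute at most $2s_e(y)$. Now $\|\theta\|_\infty\le Z^{-18}$ gives c).

**Cost.** Toggles, refreshes and checkpoints cost $EZ^{O(1)}$ in total. Loading prices, reading $h$ and updating counters cost $nZ^{O(1)}$ per round. Algorithm 1 costs $O(T(n+NT))$. Since $T=NZ^{41}$ and $nN\le2E$, the bound follows. ∎

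## 9. Omitted proofs in Section 4: Primal-Dual Extension with Momentum

*Proof of Lemma 6.* We abort the algorithm after $T$ operations of Algorithm 1, or as soon as more than $T$ coordinates are released. We will see that with high probability neither happens.

The vector $\Delta-W^{-1}G^Tv'$ is the $W$-orthogonal projection of $\Delta$ onto $\ker G$. So $Gu=0$ always, and each update of $u$ has $W$-norm at most $\eta K$. In particular $\|u\|_W\le T\eta K$, and all the data in (7) are polynomially bounded.

**Solving the subproblem.** Expand the quadratic in (7) around a current feasible point. Replace each second-order term $W_{jj}t^2/2$ by its interpolant at $0$ and at the points $\pm2^i$ in a polynomial range. The interpolant lies between $W_{jj}t^2/2$ and $W_{jj}t^2$, up to an inverse-polynomial error as small as we wish.

The resulting model is a sum of convex piecewise linear functions of potential differences, so it is dual to a minimum-cost flow problem. We solve it by (F3), after rounding the data finely and the constraints inward; $h=0$ is strictly feasible. Comparison with the half-step toward the true minimizer shows that the objective error halves, up to rounding errors.

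The objective (7) is $E^{-O(1)}$-strongly convex. Hence $O(\log E)$ repetitions give a feasible $h$ within any prescribed inverse-polynomial distance of its minimizer.

Let $y'=y+h'\in P$, with cluster coordinates chosen so that $\|Dh'\|_1=\mathcal N(h')$. Then $h'$ is feasible for (7). The supergradients of $\pi$ at $x\ge1$ lie in $[1/x,2/x]$. The optimality condition, with an additive $1$ for the inexact solution, therefore gives
$$\begin{aligned}\langle c_v,h\rangle+\langle\Delta,u+\Delta\rangle_W&+\tfrac18\|z\|_1+\frac Z2\sum_{e\in R}\frac{x_e(h')}{x_e(h)}\\&\le\langle c_v,h'\rangle+\langle\Delta,Dh'\rangle_W+\tfrac18\mathcal N(h')+3nZ^2+1 .\end{aligned}\tag{9}$$

**Violations are small.** An explicit edge has $\chi_e=0$. An unreleased coordinate has $\tau|z_j|\le\tau|u_j|+\tau\|\Delta\|_W\le2\eta$. By (5), $\chi_e\le4\eta$ for every edge.

Condition on the past and on $\vartheta\ge\eta/T$; the sample is independent of $\vartheta$. Round $\tau$ and the entries of $\tau z$ toward zero to multiples of $\vartheta/6$. Since $\|\tau z\|_1\le8\gamma$, there are $E^{O(\gamma/\vartheta)}$ possible outcomes. By (5), an outcome gives an estimate of each $\tau(1-x_e(h))$ with error at most $\vartheta/2$.

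Consider the set of edges whose estimate exceeds $\vartheta/2$. It contains every edge with $\chi_e>\vartheta$, and it contains no sampled edge. A fixed set holding a fraction $p$ of the weight is missed by the sample with probability at most $\exp(-pnZ^{10})$. By a union bound over the outcomes, the doubled edges hold with high probability a fraction at most $Z\gamma/(\vartheta nZ^{10})$ of the weight.

Averaging over $\vartheta$, the expected relative growth of the total weight in one round is
$$O\Big(\frac{Z\gamma\log T}{\eta nZ^{10}}\Big)\le\frac1T .$$
By Markov's inequality, the total weight stays polynomial with high probability. Each edge is then doubled $O(\log E)$ times.

Now condition instead on the accepted step. Edge $e$ is doubled with probability $p_e=(\chi_e-\eta/T)_+/(4\eta)$. The process $\exp(\frac12\sum p_e)\,2^{-\#\text{doublings of }e}$ is a nonnegative supermartingale. So $\sum p_e=O(\log E)$ for all edges with high probability, and
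$$\sum_{\rm rounds}\chi_e=O(\eta\log E)\le1/Z .$$

We have $\hat h=\sum(1+\theta)\tau h+Q\theta^{\rm init}$, where $\theta^{\rm init}$ lists the coefficients of the initial columns. By (5), the last term changes any $x_e$ by at most $2Z\|\theta\|_\infty$. Since $\sum\tau\le1$ and $\|\theta\|_\infty\le Z^{-18}$, at all times
$$x_e(\hat h)\ge5/6,\qquad\text{and hence}\qquad s(y+\tfrac34\hat h)\ge s(y)/8 .\tag{10}$$

**Energy.** In step 4, the update of $u$ increases the kinetic energy $\|u\|_W^2/(2K)$ by at most $\tau\langle\Delta,u\rangle_W+\frac\tau2\|\Delta\|_W^2$. A release lowers this energy by at least $\eta^2K/4$. After $k$ releases,
$$\sum\tau\langle\Delta,u+\Delta\rangle_W\ge\frac{k\eta^2K}4+\frac12\sum\tau\|\Delta\|_W^2 .\tag{11}$$

Next we bound the determinant in (3). We have $H_0=\frac{\xi^2}2GG^T$. Let $H_1=\frac{\xi^2}2GW^{-1}G^T\succeq H_0$, with the latest $W$. Each release multiplies $\det H_1$ by at most $T^2$.

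The residual of a round is $r=\tau Gz=\tau G\Delta$. Since $W$ only decreases, $r^TH_1^{-1}r\le2\tau^2\|\Delta\|_W^2/\xi^2$, with the $W$ of that round. Using the bound on $H$ in Lemma 2, $\tau\le1/K$ and $K=Z^{80}\gamma$, we get
$$\frac\gamma\lambda\ln\frac{\det H}{\det H_0}\le\frac{2k\gamma\ln T}\lambda+\frac{2\gamma}{\lambda^2}\sum\tau^2\|\Delta\|_W^2\le k\Big(\frac{\eta^2K}4-\gamma\Big)+\frac14\sum\tau\|\Delta\|_W^2 .\tag{12}$$

Consider a round with $\alpha=1$. If $\delta$ is given by the second or third term of its minimum, then $\frac\tau4\|\Delta\|_W^2+\frac\tau8\|z\|_1\ge\gamma$. There are at most $K+1$ other rounds with $\alpha=1$, and $\gamma(K+1)\le2n$. Combining (3), (11) and (12) yields
$$\langle c/\mu,\hat h\rangle+\frac\gamma4(t+k)\le\sum\tau\Big(\langle c_v,h\rangle+\langle\Delta,u+\Delta\rangle_W+\tfrac18\|z\|_1\Big)+2n .\tag{13}$$

**Termination.** By (9) with $h'=0$, the right side of (13) is at most $4nZ^2$. By (10), (6) and $A\hat h=0$, we have $\langle c/\mu,\hat h\rangle\ge-\frac43\Lambda$. So $t+k\le6\Lambda/\gamma=6KZ^3<T$ at all times. The algorithm therefore ends with $\sum\tau=1$.

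**The certificate.** Step 4 gives
$$\sum\tau W\Delta=G^T\sum\tau v'+b,\qquad b=\frac1K\sum W(u_{\rm new}-u_{\rm old}).$$
Up to the release of coordinate $j$, the sum defining $b_j$ telescopes to at most $2\eta$ in absolute value. After the release it telescopes to at most $2\eta$ as well, because $W_{jj}=T^{-2}$ and $|u_j|\le T\|u\|_W\le T^2\eta K$. So $\|b\|_\infty\le4\eta\le1/8$.

For $e\in R$ put $\bar x_e=\sum\tau x_e(h)\ge1$. Multiply (9) by $\tau$ and sum over the rounds. Using (13), Jensen's inequality, $GD=A$ and $A\hat h=0$, we obtain
$$\frac Z2\sum_{e\in R}\frac{x_e(h')}{\bar x_e}\le\langle c_{\bar v},h'-\hat h\rangle+\tfrac14\mathcal N(h')+4nZ^2 .\tag{14}$$

For $e\in R$, every round has $x_e(h)\ge1$, so the bound on $\theta$ gives $x_e(\hat h)\ge\bar x_e/2$. With (10),
$$\frac{s_e(y_R)}{s_e(y)}=\tfrac34x_e(\hat h)-\tfrac12\ge\tfrac3{20}x_e(\hat h)\ge\frac{\bar x_e}{14}.$$
Also $s_e(y')/s_e(y)\le x_e(h')$. Add $3/4$ of (14) to $1/4$ of (6). The term $\mathcal N(h')$ is absorbed, and the linear terms combine to $\mu^{-1}\langle c+A^Tv_R,y'-y_R\rangle$. The constant is $3nZ^2+\Lambda/4\le\Lambda/3$. This proves (8).

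**Cost.** We omit factors $Z^{O(1)}$.

- Apply (F6) to $GG^T$ with block size $\min\{N,\lceil\sqrt n\rceil\}$. The preprocessing costs $Nn$, and a solve costs $N\sqrt n$.
- The matrices $H$ and $GW^{-1}G^T$ differ from multiples of $GG^T$ by at most $T$ rank-one updates. So step 4, a release, and an operation of Algorithm 1 each cost $n+N\sqrt n$.
- There are at most $n+N\sqrt n$ explicit edges, so steps 1 and 2 have the same cost.
- By (5), an edge with $\chi_e>\vartheta$ meets a coordinate with $\tau|z_j|>\vartheta/2$. There are at most $16\gamma/\vartheta$ such coordinates, each with at most $N$ non-box edges. So step 5 has expected cost $n+N\sqrt n$.

Over $T$ operations the total is $(n^{3/2}+Nn)Z^{O(1)}$. Since $m\le N$, this is $EZ^{O(1)}$. ∎
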